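\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator\sym{Sym}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Hom{Hom}

\begin{document}

\title{Intersecting subgroups and infinite Kronecker towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two finite extensions of a number field $k$ are Kronecker equivalent if, up to finitely many exceptions, the same primes of $k$ have a factor of degree one in each. Equivalently, the two Galois actions have the same derangements, and so the same intersecting families. A problem going back to Jehne (1977) asks whether a Kronecker class can contain an infinite tower of fields. We prove that such towers exist over every number field, and that the bottom field can be prescribed. There is an absolute constant $r$ such that every extension $K/k$ whose automorphism group involves a direct product of $r$ groups of odd prime order lies at the bottom of an infinite Kronecker tower. This applies to almost all cyclotomic fields, and to every Galois extension with group $\sym(n)$ for large $n$. The Galois groups along such a tower are transitive groups of unbounded degree whose derangement graphs have bounded chromatic number.
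\end{abstract}

\maketitle

\section{Introduction}

The theorem of Erd\H{o}s, Ko and Rado~\cite{EKR} suggests a question about every transitive permutation group $G$. Call a subset of $G$ \emph{intersecting} if any two of its elements agree on a point. How large can such a set be? The intersecting sets are the cocliques of the \emph{derangement graph} $\Gamma_G$, in which $g$ and $h$ are adjacent when $gh^{-1}$ has no fixed point. Frankl and Deza~\cite{FD} showed that a point stabilizer is a largest intersecting set in $\sym(n)$. Meagher and Razafimahatratra~\cite{MR} proved the same for the actions on unordered pairs and, for $n\geq 5$, on ordered pairs. The actions on ordered $t$-tuples are now understood for all $t$ once $n$ is large~\cite{KKLS}.

Other groups behave very differently. The \emph{intersection density} of $G$ is the size of a largest intersecting set divided by the order of a point stabilizer. If $G$ has degree $n$, then a clique of size $s$ in $\Gamma_G$ bounds this density above by $n/s$, while an intersecting subgroup of index $s$ bounds it below by $n/s$.

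\begin{thm}[Meagher, Razafimahatratra, Spiga~\cite{MRS}; Cazzola, Gogniat, Spiga~\cite{CGS}]
Let $G$ be transitive of degree $n$. Then $\Gamma_G$ has a clique of size $3$ if $n\geq 3$, and a clique of size $4$ if $n>30$.
\end{thm}

It is asked in \cite[Question 6.1]{MRS} whether the clique number of $\Gamma_G$ must tend to infinity with the degree; see also \cite[Conjecture 3.28]{Harper}. This holds for innately transitive groups~\cite{FPS}. Anzanello and Spiga~\cite{AS} showed that a positive answer is equivalent to a conjecture of Neumann and Praeger (\cite{Praeger}, \cite[11.71]{Kourovka}). The conjecture says that if subgroups $U,U'$ of a finite group $G$ satisfy $\bigcup_g U^g=\bigcup_g U'^g$, then $|G:U|$ is bounded in terms of $|G:U'|$. The main evidence for it is the following.

\begin{thm}[Praeger~\cite{Praeger}; Fusari, Harper, Spiga~\cite{FHS}]
If a normal subgroup $N$ of a finite group $G$ is the union of the $G$-conjugates of a subgroup $U$, then $|N:U|$ is bounded in terms of $|G:N|$ and the number of $G$-chief factors of $N$.
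\end{thm}

Behind these questions lies a problem about number fields. The \emph{Kronecker set} of a finite extension $K/k$ is the set of primes of $k$ that have a factor of residue degree one in $K$. Two extensions of $k$ are \emph{Kronecker equivalent} if their Kronecker sets differ in finitely many primes. By Chebotarev's theorem, this says that the Galois actions on the $k$-embeddings of the two fields have the same derangements. Jehne~\cite{Jehne} introduced this relation and constructed equivalence classes with infinitely many members. The problem of whether a class can contain an infinite \emph{tower} of fields goes back to his work; see \cite{Klingen,Praeger} for the subject. The Neumann--Praeger conjecture predicts that it cannot. Our main theorem solves this problem.

\begin{thm}\label{main}
There is an integer $r$ with the following property. Let $K/k$ be an extension of number fields, and suppose that some subgroup of $\Aut(K/k)$ has a quotient that is a direct product of $r$ groups of odd prime order. Then there is an infinite tower of number fields
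\[
K=K_0\subsetneq K_1\subsetneq K_2\subsetneq\cdots
\]
all having the same Kronecker set over $k$.
\end{thm}

The $r$ primes may be equal or distinct, and $r$ does not depend on $k$. Thus infinite Kronecker towers exist over every number field, and one starts at each Galois extension with group $\sym(n)$, $n\geq 3r$. Some hypothesis on $K/k$ is needed, since a quadratic extension is alone in its class~\cite{Saxl}. Over the rationals the theorem has the following elementary consequence.

\begin{cor}\label{poly}
For every $m$ in a set of positive integers of density one, there are monic irreducible polynomials in $\Z[x]$ of arbitrarily large degree that have a root modulo every prime $p\equiv 1 \pmod m$.
\end{cor}

Passing to Galois groups, we get a statement about intersecting permutations.

\begin{cor}\label{graphs}
Let $H$ be a finite group, some subgroup of which maps onto a direct product of $r$ groups of odd prime order. There are transitive groups $G$ of arbitrarily large degree $n$ in which the elements with a fixed point form a normal subgroup with quotient $H$. The graph $\Gamma_G$ is then complete multipartite with $|H|$ parts, and the intersection density is $n/|H|$.
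\end{cor}

In particular, the question of \cite{MRS} has a negative answer, and the Neumann--Praeger conjecture fails for a set of indices $|G:U'|$ of density one. Theorem~\ref{main} asks for a good deal more than this failure. Finite counterexamples, even when realized as Galois groups, may each live over a different field $K$, and then they say nothing about any single Kronecker class. To build a tower over a given field we solve infinitely many non-split embedding problems in succession. Their obstructions have to be removed without leaving the Kronecker class.

The proof is an iteration. Suppose that each element of the absolute Galois group of $K$ has a conjugate that fixes the field $F$ built so far. We carry along a finite quotient of the absolute Galois group of $F$, in which this conjugate is either trivial or has large order modulo a normal subgroup with cyclic quotient. Elements of the second kind act without fixed points on the groups used to enlarge $F$, and so they keep a fixed point at every later stage. Elements of the first kind keep a fixed point because certain modules are covered by the translates of a subgroup. Each use of such a covering consumes part of the finite quotient. The group-theoretic task is to regain more than is consumed, and the surplus pays for removing the obstructions.

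In Section~\ref{background} we set up a language for such iterations and prove a lemma on embedding problems. Section~\ref{codes} constructs the coverings, and Section~\ref{ladders} obtains the surplus. In Section~\ref{roots} these constructions are realized over number fields. Section~\ref{proof} completes the proofs.

\section{Background}\label{background}

Number fields lie in a fixed algebraic closure of $\mathbb Q$. We write $G_F$ for the absolute Galois group of $F$, and $G_v\leq G_F$ for a decomposition group at a place $v$. Homomorphisms on these groups are continuous. The $p$-part of an integer $n$ is written $n_p$.

An automorphism of a finite group is \emph{fixed-point-free} if it fixes only the identity. This holds if some power of it is fixed-point-free. It also holds if the automorphism is fixed-point-free on an invariant normal subgroup and on the quotient. We use the following fact throughout: \emph{if $h$ is fixed-point-free on a finite normal subgroup $R$, then every element of $Rh$ is $R$-conjugate to $h$.} Indeed, $h$ has $|R|$ distinct $R$-conjugates, and they all lie in $Rh$.

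\subsection{Procedures}

A \emph{procedure} from $H$ to $H'$ is a finite sequence of finite groups, starting at $H$ and ending at $H'$, in which each group $J$ is followed by a group $J'$ in one of three ways.
\begin{itemize}
\item A \emph{restriction}: $J'$ is a subgroup of $J$.
\item A \emph{quotient}: an epimorphism $J\to J'$ is given.
\item An \emph{extension}: an epimorphism $J'\to J$ is given, whose kernel $V$ is an abelian $\ell$-group for some prime $\ell$ and satisfies one of these conditions as a $J$-module.
\begin{enumerate}[(A)]
\item $V^R=0$ for some normal subgroup $R$ of $J$ that has order prime to $\ell$ and lies in $[J,J]J^{\ell-1}$.
\item $\ell$ is odd and $V$ is induced from a module with trivial action of a subgroup of $J$.
\end{enumerate}
\end{itemize}

A procedure defines a game whose position is an element of the current group. At an extension, an opponent replaces the position by any preimage. At a quotient, it is replaced by its image. At a restriction, we must replace it by a $J$-conjugate that lies in $J'$, and we lose if there is none. We may also conjugate at any other time. The procedure \emph{takes $h$ to $X$} if, starting from $h$, we can force the game to finish in the set $X\subseteq H'$.

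A \emph{realization} of a procedure attaches to each of its groups $J$ a number field $F$ and an epimorphism $\varphi\colon G_F\to J$, as follows. At a restriction, $G_F$ is replaced by $\varphi^{-1}(J')$. At a quotient, $\varphi$ is composed with $J\to J'$. At an extension, $\varphi$ is replaced by a surjective lift. Since all these maps are onto, each conjugation in the game can be carried out in $G_F$. This proves the following.

\begin{lem}\label{game}
Suppose that a procedure takes $h$ to $X$ and has a realization from $(F,\varphi)$ to $(F',\varphi')$. Then each $g\in G_F$ with $\varphi(g)=h$ has a $G_F$-conjugate $g'\in G_{F'}$ with $\varphi'(g')\in X$.
\end{lem}

\subsection{Embedding problems}

Call $\varphi\colon G_F\to J$ \emph{primary at} a finite place $v$ if it is unramified at $v$ or $\varphi(G_v)$ has prime power order. Call it \emph{primary} if this holds at all finite places. This property is preserved by restrictions and quotients. A procedure from $H$ is \emph{realizable} if every primary epimorphism $G_F\to H$, for every number field $F$, starts a realization in which all the maps are primary.

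For a finite $G_F$-module $V$, let $V'=\Hom(V,\overline{\mathbb Q}^{\times})$. We use the following standard results; see \cite[Chapters III, VII and VIII]{NSW}.
\begin{itemize}
\item A map $\varphi\colon G_F\to J$ lifts to an extension of $J$ by $V$ if and only if the pullback of the extension class, called the \emph{obstruction}, vanishes in $H^2(F,V)$. The lifts up to $V$-conjugacy then form a torsor under $H^1(F,V)$. The same holds for each $G_v$.
\item Local duality: at a finite place, $H^i(F_v,V)$ is dual to $H^{2-i}(F_v,V')$, and restriction is dual to corestriction. For $i=1$ the duality also holds at infinite places.
\item Poitou--Tate duality: the group of everywhere locally trivial classes in $H^2(F,V)$ is dual to the corresponding subgroup of $H^1(F,V')$.
\item Let $\Sigma$ be a finite set of places that contains the infinite places, the divisors of $|V|$ and the places where $V$ ramifies. Write $H^1_\Sigma$ for the classes unramified outside $\Sigma$. Then $H^1_\Sigma(F,V)$ and $H^1_\Sigma(F,V')$ are finite, and their images in the sums of the local groups over $\Sigma$ are exact annihilators of each other.
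\end{itemize}

The next lemma follows the method of Scholz, Reichardt and Neukirch~\cite{Neukirch}, in which new ramification is confined to well-chosen auxiliary primes.

\begin{lem}\label{embed}
Let $J'\to J$ be an extension whose kernel $V$ satisfies {\rm(A)} or {\rm(B)}, and let $\varphi\colon G_F\to J$ be onto.
\begin{enumerate}[\rm(i)]
\item If $\varphi$ lifts to $J'$ on every $G_v$, then $\varphi$ lifts to $J'$.
\item Suppose that $\varphi$ lifts to $J'$, and let lifts on $G_v$ be prescribed for $v$ in a finite set $\Sigma_0$ of finite places. Then there is a surjective lift that agrees with these up to $V$-conjugacy, and that is primary at every finite place outside $\Sigma_0$ at which $\varphi$ is primary.
\end{enumerate}
\end{lem}

\begin{proof}
We first claim that a class $\xi\in H^1(F,V')$ that is trivial at almost all places is zero. By Chebotarev's theorem, $\xi$ is inflated from any finite quotient $\Delta$ of $G_F$ through which the action on $V'$ factors. Let $\ell^a$ be the exponent of $V$.

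In case (A), take for $\Delta$ the image of $G_F$ in $J\times(\Z/\ell^a)^\times$ under $\varphi$ and the cyclotomic character. The group $J/(J\cap\Delta)$ is abelian of exponent dividing $(\ell-1)\ell^a$, so $R\leq J\cap\Delta$. Thus $R$ is a normal subgroup of $\Delta$ of order prime to $\ell$, and $(V')^R=0$. Hence $H^1(\Delta,V')=0$. In case (B), Shapiro's lemma reduces us to trivial action on $V$. We may then take $\Delta\leq(\Z/\ell^a)^\times$. This group is cyclic, so it is the decomposition group at infinitely many places. The claim follows, and Poitou--Tate duality gives (i).

For (ii), fix a lift $\psi_0$. Enlarge $\Sigma_0$ to a finite set $\Sigma$ containing the infinite places, the divisors of $\ell$ and the places where $\psi_0$ ramifies. At each added place prescribe a local lift as follows. If $v$ is finite and $\varphi$ is unramified there, take an unramified lift. Otherwise, if $\varphi(G_v)$ has order prime to $\ell$, take a lift with isomorphic image, using the Schur--Zassenhaus theorem. In the remaining cases take $\psi_0$. For each $x\in V$, add to $\Sigma$ one more place with $\varphi(G_v)=1$, and prescribe the unramified lift sending Frobenius to $x$. These last conditions force surjectivity.

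Let $\Pi$ be the set of places outside $\Sigma$ at which $\varphi(G_v)$ is an $\ell$-group. Suppose that $\xi\in H^1_\Sigma(F,V')$ is trivial at all places of $\Pi$, and choose a finite quotient of $G_F$ through which $\varphi$ and $\xi$ factor. By Chebotarev's theorem, $\xi$ is trivial on each cyclic $\ell$-subgroup of this quotient. Restriction to a Sylow $\ell$-subgroup is injective, so $\xi$ is trivial on every cyclic subgroup. By the claim, $\xi=0$. Hence there is a finite set $\Pi_0\subseteq\Pi$ such that no nonzero class in $H^1_\Sigma(F,V')$ is trivial throughout $\Pi_0$.

It follows that the map
\[
H^1_{\Sigma\cup\Pi_0}(F,V)\longrightarrow\bigoplus_{v\in\Sigma}H^1(F_v,V)
\]
is onto. Indeed, an element annihilating its image, extended by zero on $\Pi_0$, comes from a class in $H^1_{\Sigma\cup\Pi_0}(F,V')$ that is trivial on $\Pi_0$. This class lies in $H^1_\Sigma(F,V')$, so it is zero. We can therefore twist $\psi_0$ to a lift that has the prescribed behaviour on $\Sigma$ and is unramified outside $\Sigma\cup\Pi_0$. At a place of $\Pi_0$ its image is an $\ell$-group.
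\end{proof}

\section{Marked groups and codes}\label{codes}

\subsection{Marked procedures}

Fix $c=15^4$. The letters $p,q$ denote the primes $3,5$ in either order. Let $C=\langle\sigma\rangle$ be cyclic of order $c$ or $c^2$, and put $D=\langle\sigma^c\rangle$. A \emph{marked group} is a finite group $H$ with an epimorphism $\chi\colon H\to C$. An element $h$ is \emph{regular} if $\chi(h)$ generates $C$, and \emph{quiet} if $\chi(h)\in D$. If $C$ acts on a group $R$, then $R\rtimes H$ is formed with $H$ acting through $\chi$.

A procedure is \emph{marked} if its groups are marked, its maps respect $\chi$, and each extension of a group $J$ either satisfies (A) with $R\leq[\ker\chi,J]$ or has a central kernel of odd order. It is \emph{safe} if, at each restriction $J'\leq J$, every regular element of $J$ has a conjugate in $J'$. \emph{In marked procedures our strategies conjugate quiet elements only by elements of $\ker\chi$.}

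A finite group $R$ with a $C$-action can be carried through a marked procedure as a \emph{spectator}, by replacing each group $J$ with $R\rtimes J$. This preserves safety and the strategies for quiet elements, which leave the $R$-component unchanged.

\subsection{Codes}

Let $R$ be a finite group with a $C$-action, and let $B$ be a finite abelian group. A \emph{$B$-code} on $R$ is an additive group of functions $R\to B$ such that
\begin{itemize}
\item it is invariant under left translations, under $\sigma$ and under $\Aut(B)$;
\item evaluation at $1$ maps it onto $B$; and
\item each of its members has a zero.
\end{itemize}
An $\F_\ell$-code $\cV$ has \emph{strength} $s$ if any $s$ of its members have a common zero. Then $\cV\otimes B$ is a $B$-code for every $\F_\ell$-space $B$ of dimension at most $s$. Coverings of this kind are the classical source of Kronecker equivalent fields~\cite{Jehne,Klingen}. We need versions that are compatible with a fixed-point-free automorphism.

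Let $\E$ and $\F$ be finite fields, and let $\zeta\in\E^\times$ and $\eta\in\F^\times$ have orders dividing $c$. Let $W(\E,\F^e)$ be the wreath product consisting of the permutations
\[
(y,z)\mapsto(y+a,\ z+b(y))
\]
of $\F^e\times\E$, where $a\in\F^e$ and $b\colon\F^e\to\E$ is any function. Its \emph{base group} is given by $a=0$. Let $\sigma$ act by conjugation with $(y,z)\mapsto(\eta y,\zeta z)$.

\begin{lem}\label{wreath}
Given $\beta$, the following holds for all large $e$. For every abelian group $B$ of order at most $\beta$ and prime to $|\E|$, the group $W(\E,\F^e)$ has a $B$-code in which the base group fixes only $0$. Likewise, for a given prime $\ell\nmid|\E|$, it has an $\F_\ell$-code of any given strength once $e$ is large.
\end{lem}

\begin{proof}
Put $Y=\F^e$ and $s=|\E|\beta^{|\E|+1}$. We first find an $\eta$-invariant set $S\subseteq Y$ such that, whenever $A'\subseteq A\subseteq Y$ and $|A|\leq s$, some $a$ satisfies $(S+a)\cap A=A'$. Include each $\langle\eta\rangle$-orbit in $S$ independently with probability $1/2$. For all but at most $cs^2$ values of $a$, the points of $A-a$ lie in distinct orbits. For given $a$, at most $cs^2$ values of $a'$ make $A-a$ and $A-a'$ meet a common orbit. So there are at least $|Y|/(cs^2)-1$ independent trials, each succeeding with probability at least $2^{-s}$. There are at most $(2|Y|+1)^s$ pairs $(A,A')$, and so $S$ exists for large $e$.

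Consider the functions $f\colon Y\times\E\to B$ with $\sum_z f(y,z)=0$ for all $y$. Our code consists of the functions
\[
w\mapsto\sum_{y\in S}f\bigl(w(y,0)\bigr)=\sum_{y\in S}f\bigl(y+a,b(y)\bigr).
\]
Invariance and surjectivity of evaluation are clear. The base group fixes no nonzero $f$. Since its order is prime to $|B|$, it fixes no nonzero member of the code.

It remains to find a zero. Call the function $f(y,\cdot)$ the \emph{type} of $y$, and call a type \emph{rare} if fewer than $|\E||B|$ points have it. Choose $a$ so that $S+a$ contains no point of rare type, and at least $|\E||B|$ points of each other type. The number of points of a given type in $S+a$ is then $i|\E|+j|B|$ with $i,j\geq0$. On these points, choose $b$ to take every value $i$ times and the value $0$ a further $j|B|$ times. Their total contribution is zero.

Finally, the code for $B=\F_\ell^{j}$ consists of the $j$-tuples from the code for $\F_\ell$. This gives the last assertion.
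\end{proof}

\begin{lem}\label{torus}
Let $o\in\{3,5\}$ and $s\geq1$. There is a cyclic group $E$ of order prime to $p$, on which $\sigma$ acts as a fixed-point-free automorphism of order $o$, and which has an $\F_p$-code of strength $s$.
\end{lem}

\begin{proof}
Let $b=p^a$ with $a$ odd and large, so that $b\not\equiv1\pmod o$. Let $E$ be the group of elements of norm one in $\F_{b^o}/\F_b$, and let $\sigma(x)=x^b$. A fixed point lies in $\F_b$ and satisfies $x^o=1$, so it is $1$. Take the functions $x\mapsto\operatorname{Tr}(vx)$ for $v\in\F_{b^o}$, where the trace is to $\F_p$. By the usual Gauss sum estimate, a nontrivial additive character of $\F_{b^o}$ has sum of absolute value at most $b^{o/2}$ over $E$. Hence any $s$ of these functions have at least $p^{-s}|E|-b^{o/2}$ common zeros. This is positive for large $a$, since $|E|\geq b^{o-1}$.
\end{proof}

\begin{lem}\label{split}
Let $Y$ be an elementary abelian $\ell$-group and $E$ an abelian group of order prime to $\ell$, both with an action of $C/D$. The $(Y\rtimes C)$-module $E^Y$ is a direct sum of at most $|Y|$ submodules, each of order at most $|E|^{c\ell}$.
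\end{lem}

\begin{proof}
The primitive idempotents of $\mathbb Q[Y]$ lie in $\Z[1/\ell][Y]$ and have rank at most $\ell-1$. Sum them over the $C$-orbits, and apply these sums to $E^Y=\Z[1/\ell][Y]\otimes E$.
\end{proof}

\subsection{Producing modules}

Suppose that $D$ acts trivially on $R$, that $\sigma$ is fixed-point-free on $R$, and that $V$ is a $B$-code on $R$. Let $H$ be a marked group acting on $B$ in any way. Then $H$ acts on $V$ by $(hf)(x)=h\,f(h^{-1}x)$. Evaluation at $1$ gives the last map in the sequence
\begin{equation}\label{spend}
R\rtimes H\ \longleftarrow\ V\rtimes(R\rtimes H)\ \geq\ V\rtimes H\ \longrightarrow\ B\rtimes H.
\end{equation}
If $B$ has prime power order and $V$ comes from Lemma~\ref{wreath} or Lemma~\ref{torus}, this is a marked procedure. Condition (A) holds for the base group or for $E$, respectively, and these lie in $R=[R,\sigma]$. The procedure is safe, because regular elements are fixed-point-free on $R$. It also takes every quiet $h\in H$ to $h$. For if the opponent plays $fh$, we choose $x\in R$ with $f(x)=0$. As $x$ commutes with $h$, the conjugate $x^{-1}(fh)x$ maps to $h$.

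Let $\eta\in\F_7$ have order $3$, and let $\zeta$ have order $5$ in $\F_{11}$ or $\F_{31}$. Then $\sigma$ is fixed-point-free on $W(\F_{11},\F_7^e)$ and $W(\F_{31},\F_7^e)$, since $\sigma$ is so on $\F_7^e$ and $\sigma^3$ is so on the base group. Fix $e_0$ for which Lemma~\ref{wreath} applies to both groups with $\beta=31^{7c}$. We call
\[
Z=W(\F_{11},\F_7^{e_0})\times W(\F_{31},\F_7^{e_0})
\]
a \emph{coin}. A procedure from $H$ to $H'$ \emph{of cost $n$} is a marked procedure from $Z^n\rtimes H$ to $H'$. Unspent coins are carried as spectators, so costs add when procedures are concatenated. Spare coins can be discarded by a quotient.

To \emph{produce} an $H$-module $B$ is to give a safe procedure from $H$ to $B\rtimes H$, of some cost, in which every extension splits and all groups map compatibly onto $H$.

\begin{lem}\label{produce}
There are functions $\kappa$ and $\kappa'$ such that the following hold for every marked group $H$.
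\begin{enumerate}[\rm(i)]
\item Every $H$-module of order at most $\beta$ can be produced at cost $\kappa(\beta)$, by a procedure taking each quiet $h\in H$ to $h$.
\item Let $Y$ be an elementary abelian $p$-group on which $\sigma$ is fixed-point-free of order $q$. Let $H$ act on $I=Y\times\{1,\dots,n\}$ through a homomorphism to the affine group $Y\rtimes C$ that respects $\chi$. Let $B=\bigoplus_{i\in I}B_i$ be an $\F_pH$-module with $hB_i=B_{hi}$ and $|B_i|\leq\beta$. Then $B$ can be produced at cost $\kappa'(\beta)|I|$, by a procedure taking $h$ to $h$ whenever $h$ is quiet and acts trivially on $I$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{spend}, one coin produces any module of prime power order at most $31^{7c}$. For any $e$, we can therefore pass from $H$ to $W(\F_{11},\F_7^e)\rtimes H$ at a cost depending only on $e$. We first produce the $e$ copies of $\F_7$, and then the summands of the base group given by Lemma~\ref{split}. The same applies with $31$ in place of $11$. For large $e$, one of these two groups produces any given Sylow subgroup of $B$, again by \eqref{spend}. This proves (i).

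For (ii), take $E$ and a code $\cV$ of strength at least $\log_p\beta$ from Lemma~\ref{torus}, with $o=p$. By (i) and Lemma~\ref{split}, we can produce $E^I$ at cost $\kappa(|E|^{cp})|I|$. Now use the steps of \eqref{spend} with $R=E^I$ and $V=\bigoplus_i\cV\otimes B_i$, where the $i$th copy of $E$ translates the $i$th summand. Here $H$ acts on $R$ through $Y\rtimes C$. A regular element of $Y\rtimes C$ is conjugate to a generator of $C$. The $q$th power of such a generator fixes $I$ pointwise and is fixed-point-free on $E$. So regular elements are fixed-point-free on $R$, and the procedure is marked and safe. A quiet element acting trivially on $I$ commutes with $R$, and we choose a zero in each summand separately.
\end{proof}

\subsection{Cleanings}

The next procedure leaves the group unchanged. Its purpose is arithmetic, and will appear in Section~\ref{roots}.

Take $E$ and a code $\cV$ of strength $q-1$ from Lemma~\ref{torus}, with $o=q$. Let $\sigma$ act on $B_0=\Z[\zeta_q]/p$ as the primitive $q$th root of unity $\zeta_q$. Let $s\geq1$ be largest such that every member of $\cV\otimes B_0^s$ has a zero. It exists because the translates of a nonzero function have no common zero. Put $B=B_0^s$ and $V=\cV\otimes B$. By maximality,
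\begin{equation}\label{pair}
\text{there are $f_1,f_2\in V$ with no common zero.}
\end{equation}
A \emph{$p$-cleaning} of $H$ consists of producing $E$, applying \eqref{spend} to reach $B\rtimes H$, and restricting to $H$. Its cost is an absolute constant, and it takes each quiet $h$ to $h$. It is safe, since $\sigma$ is fixed-point-free on $B$.

A marked procedure is \emph{admissible} if each of its extensions $J'\to J$ either splits, or has a $p$-group $V$ as its kernel, with $p\in\{3,5\}$, and is immediately preceded by $s$ successive $p$-cleanings of $J$, where
\begin{equation}\label{enough}
p^s\geq\exp(V)^2\,|J:C_J(V)|_p .
\end{equation}
Spectators do not affect admissibility.

\subsection{Tags}

The following lemma lets us turn a nontrivial permutation into a value of our choice of a new homomorphism. We call this value a \emph{tag}.

Let $\Theta$ be an abelian $p$-group of exponent $p^a$, written additively. Let $H$ act on a finite set $X$, preserving a partition $X=\bigsqcup_{i\in I}X_i$. Put $\Lambda=\Z[\zeta_{q^4}]$, with $\sigma$ acting as $\zeta_{q^4}$, and let
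\[
M_i=(\Z/p^a)[X_i]\otimes\Lambda .
\]
Let $A_i$ be the group of affine maps $M_i\to\Theta$, that is, sums of a homomorphism and a constant. Then $M=\bigoplus M_i$ is an $H$-module and $A=\bigoplus A_i$ is an $(M\rtimes H)$-module.

\begin{lem}\label{tag}
Suppose that no regular element of $H$ induces a permutation of $X$ of order divisible by $q^4$. Then a safe restriction followed by a quotient leads from $A\rtimes(M\rtimes H)$ to $H\times\Theta$. It takes each quiet $h\in H$ to $(h,0)$. If $h$ preserves some $X_i$, and all its cycles on $X_i$ have length divisible by the order of $\tau\in\Theta$, then it also takes $h$ to $(h,\tau)$.
\end{lem}

\begin{proof}
View $A\rtimes M$ as the product over $i$ of the Heisenberg groups of maps
\[
(x,z)\mapsto(x+\mu_i,\ z+\lambda_i(x)+\theta_i)
\]
of $M_i\times\Theta$, where $\mu_i\in M_i$, $\lambda_i\in\Hom(M_i,\Theta)$ and $\theta_i\in\Theta$. Let $M_i^0\leq M_i$ consist of the elements whose coefficients over $X_i$ sum to zero. Let $N$ be the subgroup defined by $\mu_i\in M_i^0$ and $\lambda_i(M_i^0)=0$ for all $i$. It is normal and $H$-invariant, and $\sum_i\theta_i$ is an $H$-invariant homomorphism from $N$ onto $\Theta$. We restrict to $N\rtimes H$ and pass to the quotient $H\times\Theta$.

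The group $(A\rtimes M)/N$ is the $\Lambda$-module $\bigoplus_i\bigl(M_i/M_i^0\oplus\Hom(M_i^0,\Theta)\bigr)$. A regular element has a power that is trivial on $X$ and acts on $\Lambda$ as a nontrivial root of unity $\zeta'$ of $q$-power order. Since $1-\zeta'$ is invertible modulo $p^a$, this power is fixed-point-free on the module. So the restriction is safe.

To get the tag $0$ we do nothing. Under the last hypothesis there is a function $\lambda_0\colon X_i\to\Theta$ with $\lambda_0(x)-\lambda_0(hx)=\tau$ for all $x$. Choose an additive map $\varepsilon\colon\Lambda\to\Z$ with $\varepsilon(1)=1$, and put $\lambda(x\otimes y)=\varepsilon(y)\lambda_0(x)$. Let $\mu=x_0\otimes1$ for some $x_0\in X_i$, and let $g$ be the map $(x,z)\mapsto(x+\mu,z+\lambda(x))$. On $M_i\times\Theta$, the conjugate $g^{-1}hg$ acts as
\[
(x,z)\mapsto\bigl(hx+(h\mu-\mu),\ z+\lambda(x)-\lambda(hx)+\tau\bigr).
\]
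As $h$ is trivial on $\Lambda$, we have $h\mu-\mu\in M_i^0$, and $\lambda-\lambda h$ vanishes on $M_i^0$. So this conjugate lies in $Nh$ and maps to $(h,\tau)$.
\end{proof}

\section{Ladders}\label{ladders}

In this section $|C|=c^2$. Put $\beta_1=c\lceil\log_2|Z|\rceil$, and let $T$ be a finite abelian $p$-group. A \emph{$p$-ladder of height $s$ over $T$} is a finite $p$-group $L$ with an action of $T\times C$ and a chain of invariant subgroups $L=L_0>L_1>\dots>L_s$, such that the following hold.
\begin{itemize}
\item $\sigma$ is fixed-point-free on $L$, and acts with order dividing $q^4$.
\item For each $j<s$ and each $\ell\in\{7,11,31\}$, the group $L_j$ has an $\F_\ell$-code of strength $\beta_1$ whose members are fixed by $T$ and by left translations from $L_{j+1}$.
\end{itemize}
A regular element of $T\times C$ has a power that acts on $L$ as $\sigma$ does. So every regular element of $L\rtimes(T\times C)$ is conjugate into $T\times C$.

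We show that the height of a ladder can exceed its cost by any factor, and that ladders can be turned back into coins.

\subsection{Building a ladder}

\begin{prop}\label{gain}
There is a constant $\kappa_0$ with the following property. For every positive integer $\gamma$ there are a finite abelian $p$-group $T$ and an integer $w_0\geq1$ such that, for every large multiple $w$ of $w_0$, there is a safe admissible procedure of cost at most $\kappa_0w$ from $C$ to $L\rtimes(T\times C)$. Here $L$ is a $p$-ladder over $T$ of height at least $\gamma w/5$, and the procedure takes each $d\in D$ to $Td$.
\end{prop}

\begin{proof}
\emph{The group $Q$.} Let $\F$ be a finite field of characteristic $p$ containing an element $\zeta$ of order $q^3$. Note that $\zeta\notin\F_p$. Put $\eta=\zeta^q$. By Lemma~\ref{wreath}, fix $e$ such that $W(\F,\F^e)$, with these $\eta$ and $\zeta$, has $\F_\ell$-codes of strength $\beta_1$ for $\ell=7,11,31$.

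For a commutative $\F$-algebra $O$, let $Q(O)$ be the set of pairs $(a,f)$, where $a\in O^e$ and $f\in O[X_1,\dots,X_e]$ has degree less than $|\F|$ in each variable. It is a group under
\[
(a,f)(a',f')=\bigl(a+a',\ f(X+a')+f'(X)\bigr),
\]
and $Q(\F)=W(\F,\F^e)$. A pair of units $(u_1,u_2)$ of $O$ acts on it by the automorphism
\begin{equation}\label{scale}
(a,f)\mapsto\bigl(u_1a,\ u_2f(u_1^{-1}X)\bigr).
\end{equation}
This multiplies $a$ by $u_1$, and the coefficients of degree $i$ in $f$ by $u_2u_1^{-i}$. Let $\sigma$ act as $(\eta,\zeta)$. Let $Q_j$ be the kernel of $Q(\F[t]/t^j)\to Q(\F)$. Let $T_j$ be the group of pairs of elements of $\F[t]/t^j$ that are congruent to $1$ modulo $t$. It acts on $Q_j$ by \eqref{scale}, commuting with $\sigma$.

\smallskip
\emph{The group $P$.} Take $E$ and a code $\cV$ of strength $2\log_p|Q(\F)|$ from Lemma~\ref{torus}, with $o=p$. None of the choices so far depends on $\gamma$. Let $P_j$ consist of the functions
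\[
E\times E\to Q_j,\qquad(e_1,e_2)\mapsto\bigl(a(e_1),f(e_1,e_2)\bigr),
\]
such that every $\F_p$-coordinate of $a$, and of each $f(e_1,\cdot)$, lies in $\cV$. This is a group under pointwise multiplication, since for fixed $e_1$ the substitution $X\mapsto X+a'(e_1)$ is linear. It is acted on by $E\times E$, $T_j$ and $\sigma$, and evaluation at $(1,1)$ maps it onto $Q_j$.

Reduction $P_{j+1}\to P_j$ is onto. Its kernel is elementary abelian, is centralized by $P_{j+1}$ and $T_{j+1}$, and has no nontrivial element fixed by $E\times E$. Choosing first $e_1$ and then $e_2$, so as to make the coefficients of two powers of $t$ vanish, we obtain for $x\in P_j$:
\begin{equation}\label{two}
\text{if $x\equiv1\bmod t^{\nu-1}$, then $x(e_1,e_2)\equiv1\bmod t^{\nu+1}$ for some $(e_1,e_2)$.}
\end{equation}

\smallskip
\emph{The stages.} Put $g=e|\F|$ and $N=g(\gamma+1)$. Let $b$ and $n$ be large integers. Put
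\[
Y=Y_1\times\dots\times Y_{N-1},\qquad Y_j=\F^b,\qquad I=Y\times\{1,\dots,n\},\qquad w_0=|Y|,\qquad w=|I|.
\]
Let $\sigma$ act on $Y$ as a scalar of order $q$. Write $Y_{\geq j}=Y_j\times\dots\times Y_{N-1}$ and $R_j=(E\times E)^I\rtimes Y_{\geq j}$. Then $\sigma$ is fixed-point-free on $R_j$, because $\sigma^q$ is so on $(E\times E)^I$. Define
\[
H_j=P_j^I\rtimes\bigl(T_j\times(R_j\rtimes C)\bigr)\qquad(1\leq j\leq N),
\]
where $T_j$ acts in the same way on every factor. We reach $H_1=R_1\rtimes C$ from $C$ by producing $Y$, and then the summands of $(E\times E)^I$ given by Lemma~\ref{split}.

We now pass from $H_j$ to $H_{j+1}$ for each $j<N$. Starting from $d\in D$, we keep the position in $H_j$ of the form $xud$, with $x\in P_j^I$ and $u\in T_j$, where for some $\nu$ with $1\leq\nu\leq j$
\begin{equation}\label{invariant}
x\equiv1\bmod t^{\nu-1},\qquad u\equiv(1+t^\nu,\ 1+\zeta t^\nu)\bmod t^{\nu+1}.
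\end{equation}
The congruences are read in $\F[t]/t^j$, so the case $\nu=j$ includes the statement $u=1$. They hold for $j=1$. Each passage has four steps.
\begin{enumerate}[(1)]
\item Restrict $Y_{\geq j}$ to $Y_{\geq j+1}$. This is safe, since $\sigma$ is fixed-point-free on $Y_{\geq j}$. The new group preserves the set $I'$ of indices whose $Y_j$-coordinate is zero, and $|I'|=w/|\F|^b$. If $x\neq1$, we first conjugate by an element of $Y_j$ so that $x_i\neq1$ for some $i\in I'$.

\item After the necessary cleanings, extend $T_j$ to $T_{j+1}$. Call the resulting group $H$. The kernel $\Theta\cong\F^2$ is central in $H$.

\item Apply Lemma~\ref{tag} to $X=I'\times(P_j\rtimes T_{j+1})$, having produced $M$ and $A$ by Lemma~\ref{produce}(ii). Here $xu$ acts on the $i$th block as left multiplication by $x_iu$, while $R_{j+1}\rtimes C$ permutes the blocks and acts on them by automorphisms. A regular element of $H$ is conjugate into $P_j^I\rtimes(T_{j+1}\times C)$, and $\sigma$ acts on $X$ with order dividing $pq^3$. So the hypothesis of the lemma holds. Follow this by the quotient $H\times\Theta\to H$ given by multiplication. If $x_iu\neq1$ for some $i\in I'$, then the cycles on that block have length divisible by $p$, and we can multiply $u$ by any element of $\Theta$.

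\item After the necessary cleanings, extend $P_j^I$ to $P_{j+1}^I$. Condition (A) holds with $R=(E\times E)^I$.
\end{enumerate}
If $\nu<j$, we use the trivial tag in step (3). If $\nu=j$ and $x\neq1$, we make $u=(1+t^j,1+\zeta t^j)$ and keep $\nu$. If $\nu=j$ and $x=1$, we make $u=1$ and replace $\nu$ by $j+1$. This is possible because either $u=1$ already or every tag is available. In each case \eqref{invariant} holds after step (4).

\smallskip
\emph{Leaving the last stage.} Put $T=T_N$. From $H_N$, restrict to $P_N^I\rtimes(T\times C)$, which is safe. Evaluate at $(1,1)$ to reach $Q_N^I\rtimes(T\times C)$. By \eqref{two}, applied in each factor, we can arrive at a position $xud$ with $x\equiv1\bmod t^{\nu+1}$.

We claim that $xu$ is conjugate to $u$ under $Q_N^I$. If $\nu=N$, then $x=1$. Otherwise, each of $u_1-1$ and $u_2u_1^{-i}-1$ is $t^\nu$ times a unit, because $\zeta-i\neq0$ in $\F$. Conjugating by $y\in Q_N^I$ replaces $x$ by $y^{-1}x\,u(y)$, which is still congruent to $1$ modulo $t^{\nu+1}$. In each factor we can therefore remove the $a$-part of $x$ using some $y=(a',0)$, and then the $f$-part using some $y=(0,f')$. So we can reach $ud$.

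\smallskip
\emph{The ladder.} The formula \eqref{scale} with $(u_1,u_2)=(t,t^g)$ defines an injective endomorphism $\delta$ of $Q=Q(\F[t])$, since $\deg f<g$. It commutes with $\sigma$, and its image is trivial modulo $t$. Let $Q^{(j)}\leq Q_N$ be the image of $\delta^j(Q)$, for $1\leq j\leq\gamma+1$. These subgroups are invariant under $T\times C$. The group $\delta^{\gamma+1}(Q)$ contains every element of $Q$ that is trivial modulo $t^N$. Hence, for $j\leq\gamma$, the rule $\delta^j(y)\mapsto y\bmod t$ defines an epimorphism $Q^{(j)}\to Q(\F)$. It commutes with $\sigma$, is invariant under $T$, and kills $Q^{(j+1)}$.

Put $L=(Q^{(1)})^I$. For each $\sigma$-orbit $\Omega\subseteq I$ in turn, lower the factors indexed by $\Omega$ simultaneously from $Q^{(1)}$ to $Q^{(\gamma+1)}$, one level at a time. This gives a chain of length at least $\gamma w/5$. Each term but the last has a quotient $Q(\F)^\Omega$ in which the next term is trivial. The tensor product over $\Omega$ of copies of a code on $Q(\F)$ is a code of the same strength on this quotient, as one sees by fixing all variables but one.

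The element $\sigma^q$ fixes $I$ pointwise and multiplies the coordinates of $Q_N$ by $\eta^q$ and $\zeta^q\eta^{-qi}$, none of which is $1$. So $\sigma$ is fixed-point-free on $Q_N^I$, and $L$ is a ladder. For the same reason, regular elements of $Q_N^I\rtimes(T\times C)$ are conjugate into $T\times C$. We finish with the safe restriction to $L\rtimes(T\times C)$.

\smallskip
\emph{The cost.} Producing $(E\times E)^I$ costs at most $\kappa(|E|^{2cp})w$. Each step (3) costs at most $\kappa_1w/|\F|^b$, where $\kappa_1$ depends on $\gamma$ but not on $b$ or $n$. Choose $b$ with $|\F|^b\geq N\kappa_1$. The kernels in steps (2) and (4) have exponent $p$, and the current group acts on them through a group whose order has $p$-part at most $|Y||C|$. So the number of cleanings is bounded independently of $n$, as is the cost of producing $Y$. For large $n$ the total cost is at most $\bigl(\kappa(|E|^{2cp})+2\bigr)w$.
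\end{proof}

\subsection{Using two ladders}

A position that finishes at a nontrivial element of $T$ can be given any tag. Let $C_{(p)}$ and $D_{(p)}$ be the Sylow $p$-subgroups of $C$ and $D$, and let $d_{(p)}$ be the $p$-part of $d\in D$.

\begin{lem}\label{finaltag}
Let $T$ be a finite abelian $p$-group, and let $H$ be a marked group with an epimorphism onto $T\times C$ that respects $\chi$. There is a safe admissible procedure from $H$ to $H\times D_{(p)}$, whose cost depends only on $T$, with the following property. If a quiet element $h$ has image $ud$, then it takes $h$ to $(h,\tau)$ for every $\tau\in\langle d_{(p)}\rangle$, and for every $\tau\in D_{(p)}$ if $u\neq1$.
\end{lem}

\begin{proof}
Write $T=\prod\Z/p^{a_i}$ and put $\widetilde T=\prod\Z/p^{a_i+3}$. Every preimage in $\widetilde T$ of a nontrivial element of $T$ has order divisible by $p^4=|D_{(p)}|$. After six $p$-cleanings, pass to the central extension $H\times_T\widetilde T$. It acts by translation on $X=\widetilde T\times C_{(p)}$, through a $p$-group. Apply Lemma~\ref{produce}(i) and Lemma~\ref{tag}, with a single block and $\Theta=D_{(p)}$. Then pass to the quotient $H\times D_{(p)}$.
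\end{proof}

For a group $R$ with an automorphism $\sigma$, let $R^{[m]}$ denote $R^m$ with the automorphism
\[
(x_1,\dots,x_m)\mapsto(\sigma x_m,x_1,\dots,x_{m-1}).
\]
Reordering the coordinates gives $(R^{[c]})^{[m]}\cong R^{[cm]}$. We let the generator of $C$ act on $(Z^n)^{[c]}$ by this automorphism.

\begin{lem}\label{convert}
Let $L^{(3)}$ and $L^{(5)}$ be a $3$-ladder over $T^{(3)}$ and a $5$-ladder over $T^{(5)}$, both of height at least $4n$, where $n\geq1$. Put $L=L^{(3)}\times L^{(5)}$ and $T=T^{(3)}\times T^{(5)}$. There is an admissible procedure of cost zero from $L\rtimes(T\times C)$ to $(Z^n)^{[c]}\rtimes C$ that takes each element of $T^{(3)}\cup T^{(5)}$ to $1$. Its restrictions are proper, and each is to the full preimage of a subgroup of $L\rtimes(T\times C)$ containing $T\times C$.
\end{lem}

\begin{proof}
There are groups $1=B_0,B_1,\dots,B_{4n}=(Z^n)^{[c]}$ with $C$-action, such that $B_{j+1}=M_j\rtimes B_j$ and $M_j$ is an $\F_\ell$-space of dimension at most $\beta_1$, with $\ell\in\{7,11,31\}$. Put $L_j=L_j^{(3)}\times L_j^{(5)}$ and $J_j=(B_j\times L_j)\rtimes(T\times C)$, where $T$ centralizes $B_j$.

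To pass from $J_j$ to $J_{j+1}$, take the $\F_\ell$-codes $\cV_3$ and $\cV_5$ on the two factors of $L_j$. Regard $V=\cV_3\otimes\cV_5\otimes M_j$ as a $J_j$-module of functions $L_j\to M_j$. Extend to $V\rtimes J_j$, restrict $L_j$ to $L_{j+1}$, and evaluate at $1$. The extension splits and satisfies (A) with $R=L_j^{(3)}=[L_j^{(3)},\sigma]$. Evaluation is equivariant because $L_{j+1}$ and $T$ act trivially on $V$.

Suppose that the position is $u\in T^{(3)}$ and the opponent plays $fu$. The function $f(1,\cdot)\in\cV_5\otimes M_j$ has a zero $y\in L_j^{(5)}$. Since $y$ commutes with $u$, conjugating by $y$ returns us to $u$. The case $u\in T^{(5)}$ is symmetric. Finally, take the quotient of $J_{4n}$ by $L_{4n}\rtimes T$.
\end{proof}

\section{Realizing procedures}\label{roots}

\subsection{Roots}

The cyclic group $C$ has to grow as the tower is built. We allow for this by running many copies of one procedure side by side.

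Let $\sigma_m\in C\wr\sym(m)$ be the product of $(\sigma,1,\dots,1)$ and the cycle $(1\,2\,\cdots\,m)$. Put $C_m=\langle\sigma_m\rangle$. We identify $\sigma$ with $\sigma_m^m=(\sigma,\dots,\sigma)$, so that $C$ has index $m$ in $C_m$. For a marked group $H$, its \emph{$m$th root} $H^{[m]}$ is the preimage of $C_m$ in $H\wr\sym(m)$. We again write $\chi$ for the map $H^{[m]}\to C_m$. The subgroup $\chi^{-1}(C)$ consists of the tuples $(h_1,\dots,h_m)$ with all $\chi(h_i)$ equal. Note that $(R\rtimes C)^{[m]}=R^{[m]}\rtimes C_m$.

Taking the root of each group in a marked procedure gives a procedure. Indeed, a kernel $V$ becomes $V^m$, which is induced from $\chi^{-1}(C)$ acting on $V$ through the first coordinate. If $V$ is central, this gives (B). If $V$ satisfies (A) with $R\leq[\ker\chi,J]$, then $R^m$ lies in the derived subgroup of $J^{[m]}$, and $V^m$ satisfies (A). Split extensions remain split.

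For a position $(h_1,\dots,h_m)$ with quiet coordinates, we can play the $m$ games simultaneously and independently, since our strategies conjugate only by $\ker\chi$. The other positions that we need are handled by the next lemma.

\begin{lem}\label{rootsafe}
Let $U\leq H$ be marked groups such that every regular element of $H$ has a conjugate in $U$. If $h\in H^{[m]}$ and the order of $\chi(h)$ is divisible by $|C|$, then $h$ has a conjugate in $U^{[m]}$.
\end{lem}

\begin{proof}
Since $\ker\chi$ is transitive on $H/U$, the group $H^{[m]}$ is transitive on $(H/U)^m$, with stabilizer $U^{[m]}$. We have $C\leq\langle\chi(h)\rangle$; let $l$ be the index. Then $h$ permutes the coordinates in cycles of length $l$, and every coordinate of $h^l$ is regular. In one coordinate of each cycle, choose a point of $H/U$ fixed by $h^l$, and carry it around the cycle using $h$. This gives a fixed point of $h$.
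\end{proof}

\subsection{Removing the obstructions}

Cleanings work because a single element of the code always has a zero, whereas two elements need not have a common one. An unramified decomposition group is cyclic, but a ramified one can be mapped onto the group generated by the pair in \eqref{pair}. We can thus raise all local degrees at the ramified places, while individual Galois elements keep their fixed points. A large local degree kills an obstruction, as follows.

\begin{lem}\label{kill}
Let $F^*_w/F_v$ be a finite extension of non-archimedean local fields of characteristic zero. Let $V$ be a finite module of $p$-power order on which $G_v$ acts through a finite group $\Delta$. If $\exp(V)^2|\Delta|_p$ divides $[F^*_w:F_v]$, then restriction $H^2(F_v,V)\to H^2(F^*_w,V)$ is zero.
\end{lem}

\begin{proof}
The dual map is the norm $(V')^{G_w}\to(V')^{G_v}$. Let $N$ be the kernel of the action of $G_v$ on $V'$. Then $|G_v:N|_p$ divides $\exp(V)|\Delta|_p$, so $\exp(V)$ divides $|NG_w:G_w|$. The norm from $G_w$ to $NG_w$ is multiplication by this index, and hence is zero.
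\end{proof}

\begin{prop}\label{realize}
Let $m\geq1$.
\begin{enumerate}[\rm(i)]
\item The $m$th root of an admissible procedure is realizable.
\item Let $|C|=c$. Take the $m$th root of eight $3$-cleanings and eight $5$-cleanings of $Z^n\rtimes C$. Follow it by the central extensions, with kernels of orders $3^4$ and $5^4$, that replace $C_m$ by a cyclic group of order $c^2m$. This procedure is realizable.
\end{enumerate}
\end{prop}

\begin{proof}
Restrictions and quotients need no argument. Lemma~\ref{embed}(ii) handles every extension whose obstruction vanishes, and in particular every split extension. We specify extra local conditions for the cleanings, and then show that the remaining obstructions vanish.

At a given moment, let $\Phi\colon G_F\to J^{[m]}$ be the current primary epimorphism. Let $F'/F$ be the cyclic extension with $G_{F'}=(\chi\Phi)^{-1}(C)$, and let $\varphi\colon G_{F'}\to J$ be the first coordinate of $\Phi$. This map is onto. When $F$ is later replaced by $F^*$, the field $F'$ is replaced by $F^*F'$. Call a finite place $v$ of $F$ \emph{$p$-bad} if $\Phi$ is ramified at $v$ and $\Phi(G_v)$ is a $p$-group. For such a place, either $v\mid p$ or $F_v$ contains the $p$th roots of unity. In both cases every finite extension of $F_v$ has a Galois extension with group $(\Z/p)^2$.

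\smallskip
\emph{The choice in a cleaning.} Consider the split extension by $V=\cV\otimes B$ in a $p$-cleaning. In the root, its lifts are classified by $H^1(F,V^m)$. Shapiro's lemma gives compatible isomorphisms
\[
H^1(F,V^m)\cong H^1(F',V),\qquad H^1(F_v,V^m)\cong\bigoplus_{u\mid v}H^1(F'_u,V).
\]
Let $v$ be $p$-bad and $u\mid v$. The action on $V$ factors through $E\rtimes\Z/q$, which has order prime to $p$. So $G_u$ has trivial image in that group, and $H^1(F'_u,V)=\Hom(G_u,V)$. For every such $u$, prescribe a homomorphism with image $\langle f_1,f_2\rangle$, where $f_1,f_2$ are as in \eqref{pair}. The resulting lift is primary, since its image at a $p$-bad place is still a $p$-group.

Let $V_0\leq V$ consist of the functions vanishing at $1$. The first coordinate of the lift maps $G_{F'}$ onto $V\rtimes(E\rtimes\Z/q)$. Let $F''/F'$ be the extension corresponding to $V_0\rtimes\Z/q$. At the end of the cleaning, the field that has replaced $F'$ contains $F''$. The local degrees of $F''/F'$ above $u$ are the orbit lengths of the $p$-group $\langle f_1,f_2\rangle$ on the cosets of $V_0\rtimes\Z/q$. A fixed coset would give a common zero of $f_1$ and $f_2$. So all these local degrees are divisible by $p$.

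Now suppose that $s$ successive $p$-cleanings of $J$ lead from $F$ to $F^*$, and let $w$ be a $p$-bad place of $F^*$. All the intermediate epimorphisms are primary and map compatibly onto $J^{[m]}$. So the place below $w$ was $p$-bad at every moment. Therefore, for each place $w'$ of $F^*F'$ above $w$, lying over the places $u$ of $F'$ and $v$ of $F$,
\begin{equation}\label{degrees}
p^s\ \text{ divides }\ [(F^*F')_{w'}:F'_u],\quad\text{which divides }\ [F^*_w:F_v].
\end{equation}
The second divisibility holds because $F'/F$ is Galois.

\smallskip
\emph{Proof of (i).} Suppose that these cleanings precede an extension of $J$ with kernel a $p$-group $V$, and that \eqref{enough} holds. Under Shapiro's isomorphism $H^2(F^*,V^m)\cong H^2(F^*F',V)$, the obstruction for $\Phi$ corresponds to the obstruction for $\varphi$. By Lemma~\ref{embed}(i), it suffices to show that the latter vanishes at each place $w'$.

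It vanishes at the infinite places, since $p$ is odd. At a finite place not above a $p$-bad place, $\varphi$ is unramified or its local image has order prime to $p$, and so a local lift exists. Finally, the obstruction is restricted from $H^2(F',V)$, since the cleanings only restrict the map to $J$. Above a $p$-bad place it therefore vanishes by \eqref{enough}, \eqref{degrees} and Lemma~\ref{kill}.

\smallskip
\emph{Proof of (ii).} For each $p$, the obstruction is the class in $H^2(F,\Z/p^4)$ for lifting the $p$-part of $\chi\Phi$. After the eight $p$-cleanings it vanishes at all places, by the same argument using the second degree in \eqref{degrees}. It then vanishes globally by Lemma~\ref{embed}(i), and it remains zero over larger fields.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{One round}

Let $\kappa_0$ be an integer for which Proposition~\ref{gain} holds for both primes, and take $\gamma=60\kappa_0$. Let $w$ be a large common multiple of the two values of $w_0$, and put $n=3\kappa_0w$. For large $w$, a supply of $n$ coins pays for sixteen cleanings, for Proposition~\ref{gain} with both primes, and for Lemma~\ref{finaltag} with both primes. The two ladders have height at least $\gamma w/5=4n$. Fix this $n$.

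For $m=1,c,c^2,\dots$, define
\[
H(m)=(Z^n)^{[m]}\rtimes\Z/cm.
\]
Let $S(m)\subseteq H(m)$ consist of the identity and of all elements whose image in $\Z/cm$ has order divisible by $c$.

\begin{prop}\label{round}
There is a realizable procedure from $H(m)$ to $H(cm)$ that takes each element of $S(m)$ to $S(cm)$, and that contains a restriction to a proper subgroup.
\end{prop}

\begin{proof}
The procedure has four parts. Each is realizable by Proposition~\ref{realize}, or is a quotient.
\begin{enumerate}[(1)]
\item Apply the procedure of Proposition~\ref{realize}(ii), paying for the cleanings from the $n$ coins. From now on $|C|=c^2$, and we are at $(Z^{n'}\rtimes C)^{[m]}$, where $n'$ coins remain.
\item Take the $m$th root of the following procedure. Apply Proposition~\ref{gain} for $p=3$, and then for $p=5$ with the first output as a spectator. This leads to $J=L\rtimes(T\times C)$, in the notation of Lemma~\ref{convert}. Apply Lemma~\ref{finaltag} for both primes, and discard any spare coins, to reach $J\times D$.
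\item We are now at $(J\times D)^{[m]}=D^m\rtimes J^{[m]}$. The subgroup $D\leq C_m$ is central in $J^{[m]}$. Pass to $J^{[m]}$ by the epimorphism $\bigl((\tau_1,\dots,\tau_m),h\bigr)\mapsto\tau_1\cdots\tau_m\,h$.
\item Apply the $m$th root of the procedure of Lemma~\ref{convert}. It contains proper restrictions, and it ends at $\bigl((Z^n)^{[c]}\bigr)^{[m]}\rtimes C_m=H(cm)$.
\end{enumerate}
By the last assertion of Lemma~\ref{convert}, a position in $(T\times C)^{[m]}$ passes through part (4) without any conjugation, and keeps its value of $\chi$.

Suppose first that we start at an element of $S(m)$ other than the identity. By Lemma~\ref{rootsafe} it survives the cleanings in part (1). After the central extensions, its image in $C_m$ has order divisible by $c^2$. It therefore survives part (2), again by Lemma~\ref{rootsafe}. Part (3) multiplies this image by an element of order dividing $c$, so the order remains divisible by $c^2$. By Lemma~\ref{rootsafe} we can conjugate the position into $(T\times C)^{[m]}$. It then finishes in $S(cm)$.

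Suppose next that we start at the identity. After part (1) the position is some $d\in D$, that is, the tuple $(d,\dots,d)$. Playing Proposition~\ref{gain} in each coordinate, we reach a tuple with coordinates $u_i^{(3)}u_i^{(5)}d$, where $u_i^{(p)}\in T^{(p)}$. We choose the tags after seeing all these coordinates.

If $u_i^{(3)}\neq1$ and $u_i^{(5)}\neq1$ for some $i$, take $\tau_i=\sigma^cd^{-1}$ and all other tags trivial. After part (3) the position lies in $(T\times C)^{[m]}$, and its image in $C_m$ is $\sigma^c$, which has order $c$. So it finishes in $S(cm)$.

Otherwise, take $\tau_1=d^{-1}$ and all other tags trivial. After part (3) every coordinate lies in $T^{(3)}\cup T^{(5)}$. By Lemma~\ref{convert}, we finish at the identity.
\end{proof}

\subsection{Starting from a given extension}

\begin{prop}\label{seed}
There is an integer $r$ with the following property. Let $A$ be a direct product of $r$ groups of odd prime order, and let $\varphi\colon G_F\to A$ be any epimorphism. Then there is a procedure from $A$ to $H(1)$ that takes $1$ to $1$, and it has a realization that starts at $\varphi$ and ends at a primary epimorphism.
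\end{prop}

\begin{proof}
No markings are used here. Suppose that an abelian group $R$ acts on $V$, and that the translates of a subgroup $V_0$ cover $V$. The steps
\[
R\times H\ \longleftarrow\ (V\rtimes R)\times H\ \geq\ V\times H\ \longrightarrow\ (V/V_0)\times H
\]
take $1$ to $1$, and exchange the factor $R$ for $V/V_0$. We use two such exchanges.

First, let $\ell$ be an odd prime. Let $V$ be the group of functions $f\colon\Z/\ell\to\Z/2^a$ with sum zero, and let $V_0$ be given by $f(0)=0$. Write $(sf)(x)=f(x+1)$. Let the generators of
\[
R=\Z/\ell\times\Z/2^{a-1}\times\dots\times\Z/2
\]
act as $s,\ 1+2s,\ \dots,\ 1+2^{a-1}s$. Given $f\neq0$, let $2^b$ be the largest power of $2$ dividing all its values. Modulo $2$, the function $f/2^b$ is nonzero and has sum zero, so it is not constant. After a shift, $f(0)/2^b$ is even and $f(1)/2^b$ is odd. Applying $1+2^is$ when needed, for $i=1,2,\dots$ in turn, clears the binary digits of $f(0)$. So $R$ can be exchanged for $\Z/2^a$. Condition (A) holds for the subgroup $\Z/\ell$.

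Second, let $\ell$ again be an odd prime. Let $V$ be the ring of integers of the unramified quadratic extension of $\mathbb Q_\ell$, reduced modulo $\ell^a$. Put $R=V^\times$ and $V_0=\Z/\ell^a$. Each element of $V$ is a unit times a power of $\ell$, so $R$ can be exchanged for $\Z/\ell^a$. Condition (A) holds for the subgroup of order $\ell+1$. Each cyclic factor of $R$ of prime power order belongs to a prime smaller than $\ell$, or has order dividing $\ell^{a-1}$.

Induction on $\ell$, and then on $a$, now shows that any given finite abelian group can be obtained from a bounded number of groups of odd prime order. The bound does not depend on which primes these are.

The group $H(1)=Z^n\rtimes\Z/c$ is built from $\Z/c$ by $4n$ split extensions with elementary abelian kernels. For a kernel $B=\F_\ell^j$, take $R=\F_{\ell^{j+1}}^\times$, and let $\cV$ consist of the $\F_\ell$-linear functionals restricted to $R$. Any $j$ of them have a common zero in $R$. So the steps \eqref{spend}, with $V=\cV\otimes B$ and $R$ a direct factor, lead from $R\times H$ to $B\rtimes H$ and take $1$ to $1$. Condition (A) holds for $R^{\ell-1}$. We choose $r$ large enough to obtain $\Z/c$ together with these $4n$ cyclic groups. At the end we discard what remains of $A$.

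All the extensions split, so Lemma~\ref{embed}(ii) gives a realization. Let $\Sigma_0$ be the set of finite places at which $\varphi$ ramifies. Away from $\Sigma_0$ the maps remain primary. At places above $\Sigma_0$ we always prescribe the local lift given by the splitting.

We claim that after each exchange, and after each use of \eqref{spend}, the local images at these places lie in the unspent factor of $A$. Indeed, suppose this holds before the step. After the extension and the restriction, each local image lies in a $V$-conjugate of the part of $A$ that is still unspent. That part centralizes $V$, so the claim persists. Thus the final map is locally trivial above $\Sigma_0$, and it is primary.
\end{proof}

\subsection{The tower}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $r$ from Proposition~\ref{seed}. Let $F_0$ be the fixed field in $K$ of the given subgroup of $\Aut(K/k)$. Then $G_K$ is normal in $G_{F_0}$, and it lies in the kernel of an epimorphism $G_{F_0}\to A$, with $A$ as in that proposition.

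Apply Proposition~\ref{seed}, and then Proposition~\ref{round} for $m=1,c,c^2,\dots$ in turn. We obtain fields $F_0\subseteq F_1\subsetneq F_2\subsetneq\cdots$ and primary epimorphisms $\varphi_i\colon G_{F_i}\to H(c^{i-1})$ for $i\geq1$. By Lemma~\ref{game} and induction, every $g\in G_K$ has a $G_{F_0}$-conjugate in $G_{F_i}$ whose image lies in $S(c^{i-1})$. Since $G_K$ is normal in $G_{F_0}$, this conjugate lies in $G_{K_i}$, where $K_i=KF_i$. The degrees of the fields $K_i$ are unbounded. After removing repetitions, they form a strictly increasing tower starting at $K$.

The Kronecker set of $K_i$ is contained in that of $K$. Conversely, suppose that a prime $\mathfrak p$ of $k$ has a factor of residue degree one in $K$. Then $G_K$ contains a Frobenius element for $\mathfrak p$, that is, an element of a decomposition group above $\mathfrak p$ that induces the Frobenius map of $\mathfrak p$ on the residue field. Some conjugate of it lies in $G_{K_i}$, and this is again a Frobenius element for $\mathfrak p$. Hence $\mathfrak p$ has a factor of residue degree one in $K_i$.
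\end{proof}

\begin{proof}[Proof of Corollary~\ref{poly}]
The integers $m$ divisible by at least $r$ distinct primes congruent to $1$ modulo $3$ have density one, since the reciprocals of these primes have a divergent sum. For such $m$, Theorem~\ref{main} applies to $\mathbb Q(\zeta_m)/\mathbb Q$, whose Kronecker set contains all primes congruent to $1$ modulo $m$. Take the minimal polynomials of integral primitive elements of the fields $K_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{graphs}]
Choose a Galois extension of number fields $K/k$ with group $H$. Let $G$ be the permutation group induced by $G_k$ on the cosets of $G_{K_i}$. By the proof of Theorem~\ref{main}, the union of the conjugates of $G_{K_i}$ is $G_K$. So the elements of $G$ with a fixed point form a normal subgroup with quotient $H$. Two elements of $G$ are adjacent in $\Gamma_G$ exactly when they lie in different cosets of this subgroup.
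\end{proof}

\section{Further work}

The value of $r$ given by the proof is enormous, and we have not tried to reduce it. The construction also needs several independent automorphisms at the bottom of the tower. It gives no information on extensions of prime degree.

\begin{prob}
Determine the least degree of an extension $K/k$ that lies at the bottom of an infinite Kronecker tower. Can $K/k$ be cyclic of prime degree?
\end{prob}

Two primes are used in an essential way in Lemma~\ref{convert}. An element that acts nontrivially on one ladder is carried by the other, and an element that acts nontrivially on both receives a tag.

\begin{prob}
Are there a prime $\ell$, a Galois extension $K/k$ and an infinite Kronecker tower over $k$ starting at $K$, such that every field in the tower lies in the maximal pro-$\ell$ extension of $K$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AS} J. Anzanello and P. Spiga. An equivalence between a conjecture of Neumann--Praeger on Kronecker classes and a conjecture on cliques of derangement graphs. arXiv:2601.20500, 2026.

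\bibitem{CGS} M. Cazzola, L. Gogniat and P. Spiga. Kronecker classes and cliques in derangement graphs. arXiv:2502.01287, 2025.

\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado. Intersection theorems for systems of finite sets. \emph{Quart. J. Math. Oxford Ser. (2)}, 12:313--320, 1961.

\bibitem{FD} P. Frankl and M. Deza. On the maximum number of permutations with given maximal or minimal distance. \emph{J. Combin. Theory Ser. A}, 22:352--360, 1977.

\bibitem{FHS} M. Fusari, S. Harper and P. Spiga. Kronecker classes, normal coverings and chief factors of groups. \emph{Bull. Aust. Math. Soc.}, 2025. arXiv:2410.02569.

\bibitem{FPS} M. Fusari, A. Previtali and P. Spiga. Cliques in derangement graphs for innately transitive groups. arXiv:2311.05575, 2023.

\bibitem{Harper} S. Harper. Permutation groups, derangements and connections. arXiv:2611.21894, 2026.

\bibitem{Jehne} W. Jehne. Kronecker classes of algebraic number fields. \emph{J. Number Theory}, 9:279--320, 1977.

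\bibitem{KKLS} N. Keller, A. Kupavskii, N. Lifshitz and O. Sheinfeld. A complete intersection theorem for large permutation groups. arXiv:2607.00318, 2026.

\bibitem{Kourovka} E. I. Khukhro and V. D. Mazurov, editors. \emph{Unsolved Problems in Group Theory: The Kourovka Notebook}. arXiv:1401.0300.

\bibitem{Klingen} N. Klingen. \emph{Arithmetical Similarities: Prime Decomposition and Finite Group Theory}. Oxford University Press, 1998.

\bibitem{MR} K. Meagher and A. S. Razafimahatratra. 2-intersecting permutations. arXiv:2005.00139, 2020.

\bibitem{MRS} K. Meagher, A. S. Razafimahatratra and P. Spiga. On triangles in derangement graphs. \emph{J. Combin. Theory Ser. A}, 180:105390, 2021.

\bibitem{Neukirch} J. Neukirch. On solvable number fields. \emph{Invent. Math.}, 53:135--164, 1979.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg. \emph{Cohomology of Number Fields}, second edition. Springer, 2008.

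\bibitem{Praeger} C. E. Praeger. Kronecker classes of fields and covering subgroups of finite groups. \emph{J. Austral. Math. Soc. Ser. A}, 57:17--34, 1994.

\bibitem{Saxl} J. Saxl. On a question of W. Jehne concerning covering subgroups of groups and Kronecker classes of fields. \emph{J. London Math. Soc. (2)}, 38:243--249, 1988.

\end{thebibliography}

\end{document}
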